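\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bW}{\mathbb W}
\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\vf}{\mathbf f}
\newcommand{\vi}{\mathbf i}
\newcommand{\vj}{\mathbf j}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{Localisation on quiver varieties of affine type}
\author{Claude}
\date{Autonomous unpublished manuscript}

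\begin{abstract}
We prove the localisation conjectures of Bezrukavnikov and Losev for quantised Nakajima quiver varieties of all finite and affine types. The framing, the generic stability condition and the complex quantisation parameter are arbitrary.
\end{abstract}
\maketitle

The Beilinson--Bernstein Theorem says exactly when twisted D-modules on a flag variety are determined by their global sections \cite{BB}. Bezrukavnikov and Losev conjecture an equally exact answer for quantised quiver varieties, in terms of finitely many explicit hyperplanes \cite{BL,L3}. Braden, Proudfoot and Webster prove that localisation holds for sufficiently positive parameters \cite{BPW}. McGerty and Nevins give a sufficient condition for the global sections functor to be exact \cite{MN2}. Losev settles the Jordan quiver \cite{L1} and the quivers of finite and affine type $A$ \cite{L3}. His argument needs a Hamiltonian torus with finitely many fixed points, which is rarely available in types $D$ and $E$.

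Here we prove the conjecture for all Dynkin and extended Dynkin quivers (Theorem~\ref{main}). This covers the moduli spaces of instantons of every rank on the ALE spaces of types $D$ and $E$. We use no torus. Instead, we compute the global sections of simple modules by vertex operators. Their non-vanishing then becomes a statement about canonical bases and Demazure modules. The conjecture for wild quivers is not settled here.

Section 1 states the conjecture and reduces it to modules with compact support. Section 2 constructs such modules and computes their sections. Section 3 contains the non-vanishing result for vertex operators. Section 4 completes the proof.

\section{Quantised quiver varieties}

We work over $\bC$. For a quiver $Q$ without loops and with vertex set $I$, put
$$\langle\beta,\gamma\rangle=\sum_i\beta_i\gamma_i-\sum_{i\to j}\beta_i\gamma_j,\qquad (\beta,\gamma)=\langle\beta,\gamma\rangle+\langle\gamma,\beta\rangle .$$
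Let $E_\gamma$ be the space of representations of dimension $\gamma$, with its action of $G_\gamma=\prod GL(V_i)$. We treat $\kappa\in\bC^I$ both as a linear form on $\bZ^I$ and as the character $x\mapsto\sum\kappa_i\operatorname{tr}x_i$. A \emph{$\kappa$-equivariant module} is a $D(E_\gamma)$-module with a compatible rational $G_\gamma$-action whose differential is $x\mapsto x_E+\kappa(x)$. Here $x_E$ is the vector field of $x$. A vector $\beta$ is \emph{integral} if $\kappa\cdot\beta\in\bZ$.

For the rest of this section $Q$ is a Dynkin or extended Dynkin quiver. It has Kac--Moody algebra $\fg$, Weyl group $W$ and simple roots $\alpha_i$. The minimal imaginary root is $\delta$. In the Dynkin case all conditions involving $\delta$ are omitted.

Fix a dominant weight $w\ne0$ and a weight $\mu=w-v$ of the irreducible module $L(w)$. Add a vertex $\infty$ with $w\cdot\alpha_i$ arrows $\infty\to i$, and put $\tilde v=v+\alpha_\infty$. Then $(\tilde v,\beta)=-\mu\cdot\beta$ for $\beta\in\bZ^I$. Given $\kappa$ with $\kappa\cdot\tilde v=0$, define
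$$\nu\cdot\beta=\kappa\cdot\beta+\langle\beta,\tilde v\rangle,\qquad \lambda=\nu|_{\bZ^I}+\mu/2\in\bC^I .$$
Let $\theta\in\bZ^I$ be generic, extended by $\theta\cdot\tilde v=0$. A point of $T^*E_{\tilde v}$ is \emph{stable} if $\theta$ is positive on its proper non-zero subrepresentations. Quantum Hamiltonian reduction gives a quantisation $\sA^\theta_\lambda$, of period $\lambda$, of the smooth quiver variety. Put $A_\lambda=\Gamma(\sA_\lambda^\theta)$. We say that \emph{localisation holds for $(\lambda,\theta)$} if
$$\Gamma:\Coh(\sA^\theta_\lambda)\to A_\lambda\text{-mod}$$
is an equivalence. For instance, the differential operators in $\mathcal O(k)$ on $\bP^{n-1}$ correspond to $\theta>0$, $\kappa=k$ and $\lambda=k+n/2$.

We use the following standard facts \cite{BL,BPW}.
\begin{itemize}
\item $\Coh(\sA^\theta_\lambda)$ is the quotient of the category of finitely generated $\kappa$-equivariant modules by the \emph{unstable} ones, i.e., those with no stable point in their singular support. The functor $\Gamma$ is represented by the image of the projective module that represents $K\mapsto K^{G}$, where $G=G_{\tilde v}$.
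\item $A_\lambda$ is independent of $\theta$, and $A_{-\lambda}\cong A_\lambda^{op}$. Triples $(\mu,\lambda,\theta)$ in the same $W$-orbit give isomorphic quantised varieties.
\item Tensoring with the character $N\theta$ identifies $\Coh(\sA^\theta_\lambda)$ with $\Coh(\sA^\theta_{\lambda+N\theta})$. Localisation holds for $(\lambda+N\theta,\theta)$ if $N\gg0$.
\end{itemize}

Suppose that $\mu$ is dominant, which is no loss of generality. The \emph{singular hyperplanes} \cite[\S2.5]{L3} are given by
\begin{align}
\lambda\cdot\beta-\tfrac12\mu\cdot\beta&\in\bZ, & |\lambda\cdot\beta|&<\tfrac12\mu\cdot\beta+k,\label{real}\\
\lambda\cdot\delta-\tfrac12\mu\cdot\delta&\in\tfrac1k\bZ, & |\lambda\cdot\delta|&<\tfrac12\mu\cdot\delta.\label{imag}
\end{align}
Here $\beta$ is a positive real root, $k\ge1$, and $\mu+k\beta$, respectively $\mu+k\delta$, is a weight of $L(w)$. A parameter off these hyperplanes is \emph{regular}. We extend this notion to all $\mu$ by the action of $W$. Call $(\lambda,\theta)$ \emph{admissible} if $\lambda$ is regular and $(\lambda\cdot\beta)(\theta\cdot\beta)>0$ whenever $\lambda+\bZ^I$ meets a singular hyperplane parallel to $\beta^\perp$.

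\medskip\noindent
{\bf Conjecture} \cite{BL}, \cite[1.3.2, 1.3.3]{L3}.
{\em
\begin{enumerate}
\item[(a)] $A_\lambda$ has finite global dimension if and only if $\lambda$ is regular.
\item[(b)] Localisation holds for $(\lambda,\theta)$ if and only if this pair is admissible.
\end{enumerate}}
\medskip

Let us list the known parts that we need. The global dimension of $A_\lambda$ is finite if and only if $R\Gamma$ is an equivalence \cite{MN1}, \cite[\S1.4]{L3}. Localisation fails on the singular hyperplanes, and (a) implies (b) \cite[\S\S1.3, 2.5]{L3}. Statement (b) holds for the Gieseker variety, i.e., for the Jordan quiver with dimension $n$ and framing $r$. Its singular values are given by \eqref{imag} with $k\le n$ and $\mu\cdot\delta=r$ \cite{L1}. Finally, the finite dimensional modules have been counted.

\begin{theorem}[\cite{BL,L2}]\label{count}
Suppose that $A_\lambda$ has finite global dimension. Let $L'\subseteq L(w)$ be generated from the extremal weight spaces by the root vectors of all integral real roots. Then $A_\lambda$ has exactly $\dim L'_\mu$ finite dimensional simple modules.
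\end{theorem}

The next lemma is the usual reduction by slices.

\begin{lemma}\label{slices}
Let $\mu$ be dominant and $(\lambda,\theta)$ admissible. Assume (b) for all framings and all smaller dimension vectors with dominant weight. If $\Gamma(K)=0$, then for $N\gg0$ the $A_{\lambda+N\theta}$-module corresponding to $K$ is finite dimensional.
\end{lemma}
\begin{proof}
A point of the affine quiver variety is a semisimple representation. It has one simple summand of dimension $\alpha_\infty+v^0$. The others have dimension $\delta$, with multiplicities $n_1,n_2,\dots$, or dimension $\alpha_i$, with multiplicity $\hat v_i$. The slice at this point is the product of Gieseker varieties with data $(n_j,\mu\cdot\delta)$ and the variety of $Q$ with
$$\hat w=w-v^0,\qquad \hat w-\hat v=\mu+\textstyle\sum_j n_j\delta .$$
The weights of $L(\hat w)$ are weights of $L(w)$, and the latter set is closed under subtracting $\delta$. Thus the singular hyperplanes of each factor are among ours, and the pair remains admissible on it. At a non-zero point $\hat v<v$, so localisation holds on the slice.

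Let $J\subseteq A_{\lambda+N\theta}$ be the product of the two translation bimodules between $\lambda$ and $\lambda+N\theta$. It annihilates the module in question. The restriction functors for Harish-Chandra bimodules are exact and monoidal, preserve translation bimodules and detect supports \cite[\S3]{BL}. On the slices above, the translation bimodules are inverse Morita equivalences. Hence $A_{\lambda+N\theta}/J$ is supported at zero, so it is finite dimensional.
\end{proof}

It is better to give up the dominance of $\mu$. Call $(\mu,\lambda)$ \emph{adapted} if $\re\lambda\cdot\delta\ge0$ and
$$\theta_0:=\re\lambda+\mu/2$$
is dominant. The first condition gives $\theta_0\cdot\delta>0$, so the second can then be achieved by an element of $W$. Put $\theta^+=(1,\dots,1)$. A point is $\theta^+$-stable if and only if it is generated from the vertex $\infty$.

\begin{lemma}\label{exact}
If $(\mu,\lambda)$ is adapted and $\theta=\theta^+$, then unstable modules have no invariants. Consequently $\Gamma(K)=K^G$, and $\Gamma$ is exact.
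\end{lemma}
\begin{proof}
The Kirwan--Ness strata are labelled by the dimension $\eta>0$ of the quotient by the subrepresentation generated from $\infty$. The corresponding cocharacter has weight $-1$ on this quotient and weight $0$ on the subrepresentation. In this situation \cite[Theorem 1.1]{MN2} says that unstable modules have no invariants provided that
$$\lambda\cdot\eta-\tfrac12(\eta,\tilde v-\eta)\notin\bZ_{\le0}$$
for all $\eta$. The real part of this number is $\theta_0\cdot\eta+\frac12(\eta,\eta)$. Both terms are non-negative. If the second vanishes, then $\eta$ is a multiple of $\delta$ and the first is positive.
\end{proof}

\begin{lemma}\label{ineq}
Let $(\mu,\lambda)$ be adapted, $\lambda$ regular and $k\ge1$.
\begin{enumerate}
\item If $\beta$ is an integral positive real root and $\mu+k\beta$ is a weight of $L(w)$, then $\nu\cdot\beta\ge k$.
\item If $k\delta$ is integral and $\mu+k\delta$ is a weight of $L(w)$, then $\nu\cdot\delta\ge0$.
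\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) follows at once from \eqref{imag}. In its $W$-invariant form, regularity excludes \eqref{real} for every real root $\beta$ with $\mu\cdot\beta\ge0$ such that $\mu+k\beta$ is a weight.

For (1), put $m=\mu\cdot\beta$ and $l=\lambda\cdot\beta$. Then $\nu\cdot\beta=l-m/2$ is an integer and $l\ge-m/2$. If $m\ge0$, regularity gives $|l|\ge m/2+k$, whence $l\ge m/2+k$. If $k\le-m$, then $l-m/2\ge-m\ge k$. In the remaining case $k>-m>0$, and
$$s_\beta(\mu+k\beta)=\mu+(k+m)(-\beta)$$
is a weight. Regularity for $-\beta$ gives $l=|l|\ge k+m/2$.
\end{proof}

\section{D-modules on stacks of quiver representations}

In this section $Q$ is any quiver without loops. We use $\kappa$-twisted holonomic complexes on the stacks $\sM_\gamma=[E_\gamma/G_\gamma]$.

Suppose that such a complex has a non-zero stalk or costalk at a representation $R$. The group $\bC^\times$ scaling a direct summand $R'$ fixes $R$, so $\kappa\cdot\dim R'$ must be an integer. By Kac's Theorem \cite{Kac}, the dimensions of the indecomposable summands of $R$ are therefore integral positive roots. In particular, there are no non-zero complexes on $\sM_\gamma$ unless $\gamma$ is a sum of such roots. The same holds for a product of stacks with $\sM_\gamma$ as a factor.

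Let $\beta$ be an integral positive real root and $Y_\beta$ the unique indecomposable of dimension $\beta$. Call $k\beta$ \emph{isolated} if $\beta+\dots+\beta$ is its only expression as a sum of integral positive roots. In this case all stalks and costalks on $\sM_{k\beta}$ vanish off the orbit of $Y_\beta^{\oplus k}$. The stabiliser is an extension of $GL_k$ by a unipotent group. So there is exactly one simple holonomic module $C_{k\beta}$. It is regular, and
\begin{equation}\label{BGL}
\Ext^\bullet(C_{k\beta},C_{k\beta})=H^\bullet(BGL_k).
\end{equation}

\begin{lemma}\label{cusp}
Let $\beta$ be isolated and let $M$ be a finite dimensional representation of $G_\beta$. Then $\dim(C_\beta\otimes M)^{G_\beta}$ is the multiplicity in $M$ of the weight $-\kappa\cdot\beta$ of the scalars $\bC^\times\subseteq G_\beta$.
\end{lemma}
\begin{proof}
We use induction on the height. For a simple root $E_\beta$ is a point and the statement is clear. Otherwise choose $i$ with $(\alpha_i,\beta)>0$. Since $\beta=s_i\beta+(\alpha_i,\beta)\alpha_i$ is isolated, $\alpha_i$ is not integral. It follows that $s_i\beta$ is isolated for the twist $s_i\kappa$.

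A Fourier transform in some of the arrows preserves simplicity, holonomicity and the underlying $G_\beta$-module. It changes $\kappa$ by integers and preserves $\kappa\cdot\beta$. So we may assume that $i$ is a source.

Consider the open substack where $V_i\to\widetilde V=\bigoplus_{i\to j}V_j$ is injective. The reflection functor $V_i\mapsto V_i'=\widetilde V/V_i$ identifies it with an open substack of $\sM_{s_i\beta}$ for the reflected quiver. It takes $\kappa$ to $s_i\kappa$ and $C_\beta$ to $C_{s_i\beta}$. Both modules have zero costalks outside, so both are derived direct images from this open substack. Hence the invariants on either side are computed by coherent cohomology on it.

On this substack $\det V_i=\det\widetilde V\otimes(\det V_i')^{-1}$, and $\Lambda^pV_i$ has a finite resolution by the bundles $\Lambda^{p-l}\widetilde V\otimes\Sym^lV_i'$. Taking Euler characteristics, we get the statement for tensor products of the $\Lambda^pV_i$, $(\det V_i)^{-1}$ and representations of the other factors of $G_\beta$. These contain every irreducible representation and span the representation ring.
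\end{proof}

Let $\vi=(\beta_1,\dots,\beta_s)$ be a word in isolated roots with sum $\gamma$. Fix a flag of graded subspaces whose successive quotients, starting from the bottom, have dimensions $\beta_1,\dots,\beta_s$. Let $P\subseteq G=G_\gamma$ be its stabiliser and $L$ the Levi factor. Let $E_P\subseteq E_\gamma$ be the space of representations preserving the flag. Pull $\boxtimes_kC_{\beta_k}$ back to a module on $E_P$, spread it over $G\times_PE_P$, and take the direct image to $E_\gamma$. This is Lusztig's associative induction product \cite{Lu}, and we write
$$C_\vi=C_{\beta_1}*\dots*C_{\beta_s}.$$

\begin{prop}\label{residue}
Put $\nu\cdot\beta=\kappa\cdot\beta+\langle\beta,\gamma\rangle$. For a finite dimensional representation $M$ of $G$, let $\chi_M(y)$ be the trace of the element of $L$ acting by $y_k^{-1}$ on the $k$-th block. The spaces $(H^j(C_\vi)\otimes M)^G$ are finite dimensional, and the alternating sum of their dimensions is
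\begin{equation}\label{res}
\Res\ \chi_M(y)\prod_ky_k^{-\nu\cdot\beta_k}\prod_{k<l}(y_l-y_k)^{(\beta_k,\beta_l)} .
\end{equation}
Here we expand in $y_k/y_l$ for $k<l$, and $\Res$ is the coefficient of $\prod y_k^{-1}$.
\end{prop}
\begin{proof}
First take the direct image to $G/P\times E_\gamma$. Its fibre over the base point of $G/P$ is, as an $L$-module,
$$(\boxtimes_k C_{\beta_k})\otimes\Sym(E_+^*)\otimes\Sym(E_-)\otimes\det E_-,$$
where $E_+=\ker(E_P\to\prod E_{\beta_k})$ and $E_-=E_\gamma/E_P$. Let $T$ be the tangent space of $G/P$. The relative de Rham complex multiplies this class by $\det T^*\cdot\sum(-1)^j\Lambda^jT$. To get the invariant Euler characteristic on $G/P$, we multiply by $\sum(-1)^j\Lambda^jT$ once more and take $L$-invariants.

The centre of $L$ acts on $E_+^*$, $E_-$ and $T$ with weights $y_k/y_l$, $k<l$. So only finitely many symmetric powers contribute. By Lemma~\ref{cusp} all terms are finite dimensional, and the answer is the constant term of
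$$\chi_M(y)\prod_ky_k^{-\kappa\cdot\beta_k}\prod_{k<l}(y_k/y_l)^{-\langle\beta_k,\beta_l\rangle}(1-y_k/y_l)^{(\beta_k,\beta_l)} .$$
This equals \eqref{res} because $\kappa\cdot\beta_k+\langle\beta_k,\gamma-\beta_k\rangle=\nu\cdot\beta_k-1$.
\end{proof}

Now we adapt Lusztig's construction of the canonical basis to the twisted setting. Let $S$ be a finite set of isolated roots with $(\beta,\beta')\le0$ for $\beta\ne\beta'$. Let $\vf$ be Lusztig's algebra over $\mathbb Q(q)$ for this Cartan matrix, where $q=v^{-1}$ in the notation of \cite{Lu}. It is the free algebra on $S$ modulo the radical of the form
\begin{equation}\label{form}
(\vi,\vj)=(1-q^2)^{-s}\sum_\pi q^{-d(\pi)},\qquad d(\pi)=\sum_{k<l,\ \pi(k)>\pi(l)}(\beta_k,\beta_l).
\end{equation}
The sum is over the permutations taking $\vi$ to $\vj$. Observe that
\begin{equation}\label{parity}
(-1)^{d(\pi)}=\varepsilon(\vi)\varepsilon(\vj),\quad\text{where}\quad\varepsilon(\vi)=\prod_{k<l}(-1)^{\langle\beta_l,\beta_k\rangle}.
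\end{equation}

Let $B$ be the canonical basis and $B_u$ its part of degree $u\in\bN^S$. The set $\pm B$ consists of the bar-invariant elements $b$ of the divided power form with $(b,b)\in1+q\bZ[[q]]$ \cite[Ch.~14]{Lu}. We can write $b=\sum c_\vi(q)\,\vi$ with all $c_\vi$ regular at $q=\pm1$.

\begin{prop}\label{canon}
Suppose that the non-zero vectors $u_\beta\beta$, $\beta\in S$, are isolated. Each $b=\sum c_\vi\vi\in B_u$ determines a simple $\kappa$-equivariant module $K_b$ in dimension $\gamma=\sum u_\beta\beta$ such that
$$\dim(K_b\otimes M)^G=\pm\sum_\vi c_\vi(-1)\sum_j(-1)^j\dim(H^j(C_\vi)\otimes M)^G<\infty,$$
with a sign independent of $M$. Different $b$ give non-isomorphic modules, and so do different multisets of roots with sum $\gamma$.
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{ext}
\sum_j\dim\Ext^j(C_\vi,C_\vj)\,q^j=(\vi,\vj)
\end{equation}
for any two words in isolated roots with sum $\gamma$. By base change, the left side is computed on the stack of representations with two flags. Stratify this stack by the matrix $(\gamma_{kl})$ of dimensions of the doubly graded pieces.

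Let $\sF$ be the stack of tuples of representations of dimensions $\beta_k$, each with a flag with quotients of dimensions $\gamma_{k1},\gamma_{k2},\dots$. Define $\sF'$ in the same way for $\vj$. Let $c$ and $c'$ be their maps to $\sM=\prod\sM_{\gamma_{kl}}$. The stratum maps smoothly onto $\sF\times_\sM\sF'$, and the fibres are affine spaces modulo unipotent groups. Up to a shift, its contribution is therefore
$$R\Hom_\sM(c_!C,\,c'_*C').$$
Here $C$ is the $*$-pullback of $\boxtimes C_{\beta_k}$ to $\sF$, and $C'$ is the analogous $!$-pullback to $\sF'$. If a row or column of the matrix has two non-zero entries, then one of its entries is not a sum of integral positive roots. In this case $\sM$ carries no non-zero twisted complex, and the contribution vanishes.

The remaining strata correspond to the permutations $\pi$ in \eqref{form}. Such a stratum has relative dimension $-\sum\langle\beta_l,\beta_k\rangle$ over $\prod\sM_{\beta_k}$, summed over the pairs $k<l$ not inverted by $\pi$. Denote this number by $e$. Let $e_\vi$ and $e_\vj$ be the relative dimensions of the two stacks with one flag. By \eqref{BGL}, the stratum contributes $H^\bullet(B\bC^\times)^{\otimes s}$, starting in degree $e_\vi+e_\vj-2e=-d(\pi)$. By \eqref{parity} all contributions have the same parity. This proves \eqref{ext}.

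The Decomposition and relative Hard Lefschetz Theorems hold for semisimple regular holonomic modules \cite{Mo}. So $C_\vi$ is a sum of shifted simple modules, whose graded multiplicities are invariant under $q\mapsto q^{-1}$. Consider the free $\bZ[q^{\pm1}]$-module on the simple modules, with the bilinear form
$$(K,K')=\sum_j\dim\Ext^j(K,K')q^j\in\delta_{K,K'}+q\bZ[[q]].$$
Looking at lowest terms, we see that this form is anisotropic. By \eqref{ext}, the map $\vi\mapsto[C_\vi]$ descends to an isometry on $\vf$, which commutes with the bar involutions. Comparing norms by \eqref{BGL} gives $[C_\beta^{*k}]=[k]!\,[C_{k\beta}]$ for $k\le u_\beta$. Hence the divided power monomials of degree $u$ have integral images.

The image of $b$ thus has bar-invariant coefficients in $\bZ[q^{\pm1}]$ and norm in $1+q\bZ[[q]]$. So it equals $\pm[K_b]$ for a simple summand $K_b$ of some $C_\vi$. The dimension formula follows by putting $q=-1$. The last statement holds because the relevant inner products lie in $q\bZ[[q]]$.
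\end{proof}

If $\kappa$ is integral and $S$ is the set of simple roots, then the $K_b$ are Lusztig's D-modules, twisted by a character.

\section{Extremal vectors in Fock spaces}

Let $\fa$ be a symmetric Kac--Moody algebra whose components have finite or affine type. Let $\Pi$ be its set of simple roots and $\fh\cong\fh^*$ its Cartan subalgebra. Let $U$ be the enveloping algebra of its positive part. Choose an integral bilinear form $\langle\,,\rangle$ on the root lattice with symmetrisation $(\,,)$. We use $\vf$ and $B$ for the alphabet $\Pi$.

Fix $\nu\in\bZ^\Pi$ and $\xi\in\fh$ with $(\xi,\beta)=-\nu\cdot\beta$ for all $\beta\in\Pi$. Consider the Fock space
$$\Sym\Big(\bigoplus_{n>0}\fh(-n)\Big)\otimes\bC[\xi+\bZ\Pi],$$
where the group algebra of the lattice is twisted by the cocycle $(-1)^{\langle\alpha,\beta\rangle}$. It carries the vertex operators
$$Y(\beta,y)=\exp\Big(\sum_{n>0}\frac{\beta(-n)}ny^n\Big)\exp\Big(-\sum_{n>0}\frac{\beta(n)}ny^{-n}\Big)e^\beta y^{\beta(0)} .$$
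Up to signs, the residues of $Y(\pm\beta,y)$ for $\beta\in\Pi$ are the Chevalley generators of an integrable action of $\fa$ \cite{Fr,Bo}.

These residues preserve the sum of the oscillator degree and half the norm of the weight. So every weight of the submodule generated by $e^\xi$ has norm at most $(\xi,\xi)$. Therefore $e^\xi$ is \emph{extremal}: it is killed by the root vector $e_\beta$ of every real root with $(\xi,\beta)\ge0$.

Call a degree $\eta$ \emph{forbidden} in the following two cases:
\begin{itemize}
\item $\eta=k\beta$, where $\beta$ is a positive real root and $k>\max(0,\nu\cdot\beta)$;
\item $\eta$ is a positive imaginary root and $\nu\cdot\eta<0$.
\end{itemize}
Let $J=\sum U\,U_\eta$, summed over the forbidden degrees.

\begin{lemma}\label{extremal}
If $x\in U$ is a canonical basis element and $x\notin J$, then $xe^\xi\ne0$.
\end{lemma}
\begin{proof}
The canonical basis and the Fock space factor over the components of $\fa$, so we assume that there is only one. If it is affine, let $\delta'$ be its minimal imaginary root. Let $J_0\subseteq J$ be the left ideal generated by the elements $e_\beta^{\max(0,\nu\cdot\beta)+1}$ for positive real $\beta$.

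\smallskip\noindent
{\em Case 1: $\fa$ is finite dimensional, or $\nu\cdot\delta'<0$.}
Then $\xi$ is conjugate to a dominant weight, so $e^\xi$ generates an irreducible highest weight module. The subspace $Ue^\xi$ is a Demazure module. By the theorem of Joseph, Polo and Mathieu (see \cite[\S2.3]{FL}), the annihilator of $e^\xi$ in $U$ is generated by $J_0$ and the positive imaginary root spaces. Hence it lies in $J$.

\smallskip\noindent
{\em Case 2: $\nu\cdot\delta'>0$.}
Now $e^\xi$ generates an irreducible lowest weight module $V$. We show that its annihilator in $U$ lies in $J_0$. Let $N$ be the pro-unipotent group whose coordinate ring is the graded dual of $U$. Let $f\in\bC[N]$ be orthogonal to $J_0$. This means that
\begin{equation}\label{degree}
\deg_tf(n\exp(te_\beta))\le\max(0,\nu\cdot\beta)
\end{equation}
for all $n\in N$ and all positive real $\beta$. It suffices to prove that $f$ is a matrix coefficient $n\mapsto\varphi(ne^\xi)$.

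The graded dual of $V$ is the space of sections of a line bundle $\mathcal L$ on Kashiwara's thick flag manifold. Let $p$ be a torus fixed point corresponding to $e^\xi$, and let $X$ be the closure of $Np$. The thick Schubert variety $X$ is normal \cite{KSh}, and every section of $\mathcal L$ on $X$ extends to the flag manifold \cite{Kat}.

The stabiliser of $p$ in $N$ is generated by real root subgroups with $\nu\cdot\beta\le0$. By \eqref{degree}, $f$ defines a section of $\mathcal L$ on $Np$. Each boundary divisor of $X$ is the closure of an orbit $Ns_\beta p$, where $s_\beta p=\lim_{t\to\infty}\exp(te_\beta)p$ and $\nu\cdot\beta\ge0$. Consider the map
$$N\times\bP^1\to X,\qquad(n,t)\mapsto n\exp(te_\beta)p .$$
It takes $N\times\{\infty\}$ onto that orbit and pulls $\mathcal L$ back to $\mathcal O(\nu\cdot\beta)$. The pullback of our section is regular by \eqref{degree}. Thus the section has no pole along any boundary divisor. It extends to $X$, and so it is a matrix coefficient.

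\smallskip\noindent
{\em Case 3: $\nu\cdot\delta'=0$.}
Here the annihilator need not lie in $J$, and we must use that $x$ is canonical. The derived algebra of $\fa$ acts through a loop algebra $\fa_0[t^{\pm1}]$. Let $\bar\xi$ be the restriction of $\xi$ to $\fa_0$. Let $\bW$ be the global Weyl module of the loop algebra generated by an extremal vector $m$ of weight $\bar\xi$. It maps to the Fock space by $m\mapsto e^\xi$. We recall three facts about it.

First, $\bW$ is free of finite rank over a ring $R$ of Laurent polynomials, symmetric in several groups of variables. Its fibres are the local Weyl modules. Their dimension equals that of the level one Demazure module generated over $\fa_0[y]$ by an extremal vector of weight $\bar\xi$ \cite{BN,FL}.

Second, $\bW$ is the specialisation at $q=1$ of Kashiwara's extremal weight module. So $xm$ is zero or a member of its global basis \cite{Kas}. Every member of this basis is an element of a fixed $R$-basis multiplied by a product of Laurent Schur polynomials \cite[\S4]{BN}.

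Third, the annihilator of $m$ in $U$ lies in $J_0$. Indeed, the generalised global Weyl module is the quotient of $U$ by some of the relations in $J_0$. It is free over the polynomial part of $R$, of the same rank as $\bW$ over $R$ (\cite{FM,FMO}, see also \cite[\S3]{FKM}). Its map to $\bW$ is linear over this ring. The image spans every fibre, because $t\fa_0[t]$ and $\fa_0[t^{\pm1}]$ act on a fibre by the same operators. Hence this map is injective.

It follows that $xm$ is a global basis element. A Schur polynomial does not vanish when all its variables take the same non-zero value. Therefore $xm$ is non-zero in every fibre at which the variables in each group coincide.

It remains to find such a fibre as a quotient of the module generated by $e^\xi$. This module involves only the oscillators $\beta(-n)$ with $\beta\in\bC\Pi$. On this part of the Fock space the operators $\delta'(n)$, $n\ge0$, vanish. So the coefficients of
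$$T(y)=e^{\delta'}\exp\Big(\sum_{n>0}\frac{\delta'(-n)}ny^n\Big)$$
commute with all our vertex operators. For the affine simple root $\delta'-\vartheta$ we have, up to sign,
$$Y(\pm(\delta'-\vartheta),y)=Y(\mp\vartheta,y)\,T(y)^{\pm1}.$$
Specialise $e^{\delta'}$ and the $\delta'(-n)$ to numbers so that $T(y)=1+y$. We obtain the Frenkel--Kac module of level one for $\fa_0$ containing $e^{\bar\xi}$. Our loop algebra acts on it through $\fa_0[[y]]$ by $t\mapsto\pm(1+y)$.

Thus $e^{\bar\xi}$ generates the level one Demazure module. It is killed by $h\otimes y^n$ for $h$ in the Cartan subalgebra of $\fa_0$ and $n>0$. So this module is a quotient of the local Weyl module concentrated at the single point $t=\pm1$. The two have the same dimension, so they are isomorphic. Hence $xe^\xi\ne0$.
\end{proof}

For a word $\vi=(\beta_1,\dots,\beta_s)$ define a polynomial in the variables $\beta(-n)$ by
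$$F(\vi)=\Res\ \exp\Big(\sum_{k}\sum_{n>0}\frac{\beta_k(-n)}ny_k^n\Big)\prod_ky_k^{-\nu\cdot\beta_k}\prod_{k<l}(y_l-y_k)^{(\beta_k,\beta_l)} .$$
For $b=\sum c_\vi\vi\in B$ put $F(b)=\sum c_\vi(-1)F(\vi)$.

Let $\Lambda$ be a dominant weight of $\fa$. Let the word $\vi$ act on the irreducible module $L_\fa(\Lambda)$ by $f_{\beta_1}\cdots f_{\beta_s}$. Let $B_u(\Lambda)$ be the set of $b\in B_u$ outside the left ideal generated by the powers $\beta^{\Lambda\cdot\beta+1}$ of the letters. Applied to the highest weight vector, it gives a basis of $L_\fa(\Lambda)_{\Lambda-u}$ \cite[14.4.11]{Lu}.

\begin{prop}\label{nonzero}
Suppose that $\Lambda-u+\eta$ is not a weight of $L_\fa(\Lambda)$ for any forbidden $\eta$. Then $F(b)\ne0$ for all $b\in B_u(\Lambda)$.
\end{prop}
\begin{proof}
The product formula for vertex operators gives
$$e_{\beta_s}\cdots e_{\beta_1}e^\xi=\varepsilon(\vi)F(\vi)\,e^{\xi+u}.$$
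Define a semilinear map $\tau$ by $q\mapsto-q$ and $\vi\mapsto\varepsilon(\vi)\vi$. By \eqref{parity} it respects the form, so it acts on $\vf$. It preserves the divided power form and the left ideal above, and it commutes with the bar involution. Hence $\tau(b)=\pm b'$ for some $b'\in B_u(\Lambda)$.

Reverse all the words in $b'$ and put $q=1$. This gives a canonical basis element $x\in U$ with
$$xe^\xi=\pm F(b)\,e^{\xi+u}.$$
If $x\in J$, then $b'$ is, at $q=1$, a combination of words with an initial segment of forbidden degree $\eta$. The rest of such a word takes the highest weight vector to $L_\fa(\Lambda)_{\Lambda-u+\eta}=0$. This contradicts $b'\in B_u(\Lambda)$. So $x\notin J$, and Lemma~\ref{extremal} applies.
\end{proof}

\section{Localisation on quiver varieties}

We return to the setting of Section 1. Let $\Delta$ be the system of integral real roots of $Q$. Let $\Pi$ be its base, i.e., the set of $\beta\in\Delta^+$ such that $s_\beta$ permutes $\Delta^+\setminus\{\beta\}$. Distinct elements of $\Pi$ have non-positive inner product, and $\Delta$ is generated from $\Pi$ by reflections \cite[Ch.~5]{MP}. The Cartan matrix of $\Pi$ is positive semidefinite. So its Kac--Moody algebra $\fa$ is of the kind considered in Section 3.

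The root vectors for $\pm\Pi$ define a homomorphism $[\fa,\fa]\to\fg$. We write $u\mapsto\bar u$ for the map of root lattices, which need not be injective.

Consider the pairs $(\Lambda,u)$ such that
\begin{equation}\label{pairs}
\Lambda\in Ww,\qquad\Lambda\cdot\beta\ge0\ \text{ for all }\beta\in\Pi,\qquad u\in\bN^\Pi,\qquad\Lambda-\bar u=\mu .
\end{equation}
The extremal vector of weight $\Lambda$ generates a copy of $L_\fa(\Lambda)$ in $L(w)$. Every extremal weight can be made $\Pi$-dominant by reflections in $\Pi$. Hence, in the notation of Theorem~\ref{count},
\begin{equation}\label{bound}
\dim L'_\mu\le\sum_{(\Lambda,u)}|B_u(\Lambda)| .
\end{equation}
Put $\beta_\Lambda=\alpha_\infty+w-\Lambda=\tilde v-\bar u$. It is $W$-conjugate to $\alpha_\infty$, so it is an integral real root of the framed quiver. For $\beta\in\bZ^I$ we have $(\beta_\Lambda,\beta)=-\Lambda\cdot\beta$.

\begin{lemma}\label{isolated}
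The root $\beta_\Lambda$ is isolated, and so is $k\beta$ for all $\beta\in\Pi$ and $k\ge1$.
\end{lemma}
\begin{proof}
Take a non-trivial expression of $k\beta$ and cancel the copies of $\beta$. A positive multiple of $\beta$ is then a sum of other integral positive roots. The reflection $s_\beta$ keeps those positive, which is absurd.

A non-trivial expression of $\beta_\Lambda$ gives a root $\beta_\Lambda-\eta$, where $\eta\ne0$ is a sum of integral positive roots of $Q$. Its norm is $2+2\Lambda\cdot\eta+(\eta,\eta)$. The last two terms are non-negative. They cannot both vanish since $\Lambda\cdot\delta>0$. But no root has norm greater than $2$.
\end{proof}

Thus Proposition~\ref{canon} applies to the alphabet $S=\Pi\cup\{\beta_\Lambda\}$ in degree $u+\beta_\Lambda$.

\begin{prop}\label{sections}
Let $(\mu,\lambda)$ be adapted and $\lambda$ regular. Let $(\Lambda,u)$ satisfy \eqref{pairs} and let $b\in B_u(\Lambda)$. Then the product $b\beta_\Lambda$ is a canonical basis element, up to sign, and $K_{b\beta_\Lambda}$ has a non-zero invariant vector.
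\end{prop}
\begin{proof}
We pass to an auxiliary quiver with an integral twist. Let $Q'$ be a quiver with vertex set $\Pi$ and the Cartan matrix of $\fa$. Add a vertex $\infty$ with $\Lambda\cdot\beta$ arrows $\infty\to\beta$. The simple roots of this framed quiver have the same inner products as the elements of $S$.

In dimension $\tilde u=u+\alpha_\infty$, choose the twist $\kappa'$ so that the form $\nu$ of Proposition~\ref{residue} takes the same values on the simple roots as our $\nu$ takes on $S$. Then $\kappa'$ is integral and
$$\kappa'\cdot\tilde u=\nu\cdot\tilde v-\tfrac12(\tilde v,\tilde v)=0 .$$
No arrow ends at $\infty$, so the unframed quiver $Q'$ in dimension $u$ has the same $\nu$.

Let $K'_b$ be Lusztig's module on $E_u$. The module $K'=K'_b*C_{\alpha_\infty}$ is the tensor product of $K'_b$ with the polynomials in the framing arrows. It is simple, so $b\beta_\Lambda$ has norm in $1+q\bZ[[q]]$ and lies in $\pm B$. For trivial $M$, formula \eqref{res} depends only on $\nu$ and the inner products. By Proposition~\ref{canon},
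$$\dim (K_{b\beta_\Lambda})^{G}=\dim (K')^{G_u}.$$
We show that the right side is non-zero.

A forbidden degree of $\fa$ maps to one of two kinds of vectors. The first is $k\beta$, with $\beta$ an integral positive real root and $k>\nu\cdot\beta$. The second is an integral $k\delta$ with $\nu\cdot\delta<0$. By Lemma~\ref{ineq}, adding such a vector to $\mu$ never gives a weight of $L(w)$. So Proposition~\ref{nonzero} gives $F(b)\ne0$.

Regard the $\beta(-n)$ as power sums. By the Cauchy identity and Propositions~\ref{residue} and~\ref{canon}, the Schur coefficients of $\pm F(b)$ are the numbers $\dim(K'_b\otimes M)^{G_u}$. Here $M$ runs over the products of Schur functors of the spaces $V_\beta^*$. Hence there is a tensor product $T$ of the spaces $V_\beta$ with $\Hom_{G_u}(T,K')\ne0$.

Let $P_T$ be the $\kappa'$-equivariant module representing $\Hom_{G_u}(T,-)$. It surjects onto $K'$. Its associated graded module is a quotient of $\bC[T^*E_{\tilde u}]\otimes T$. Tensor products of paths starting at $\infty$ are invariant elements of the latter, and they span $T$ at every $\theta^+$-stable point. They lift to invariants of $P_T$. So the quotient of $P_T$ by the submodule generated by its invariants is unstable. If $K'$ had no invariants, it would be unstable too.

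However, the singular support of $K'_b$ contains the component of Lusztig's nilpotent variety labelled by $b$ \cite[Theorem 6.2.2]{KSa}. Since $b\in B_u(\Lambda)$, the top of a general module in this component has multiplicity at most $\Lambda\cdot\beta$ at each vertex $\beta$. This nilpotent module is therefore generated by the image of a suitable framing. So the singular support of $K'$ contains a stable point, and $K'$ has a non-zero invariant.
\end{proof}

\begin{theorem}\label{main}
Let $Q$ be a Dynkin or extended Dynkin quiver of type $A$, $D$ or $E$. Let $w$ be any framing and $\mu=w-v$ a dominant weight of $L(w)$. Let $\lambda\in\bC^I$ and let $\theta$ be generic.
\begin{enumerate}
\item[(a)] $A_\lambda$ has finite global dimension if and only if $\lambda$ lies on none of the hyperplanes \eqref{real} and \eqref{imag}.
\item[(b)] $\Gamma:\Coh(\sA_\lambda^\theta)\to A_\lambda\text{\rm-mod}$ is an equivalence if and only if $(\lambda,\theta)$ is admissible.
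\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on $\sum v_i$, for all framings at once. As recalled in Section 1, it suffices to prove (a). Both sides of (a) are invariant under $\lambda\mapsto-\lambda$, so we assume that $\re\lambda\cdot\delta\ge0$. Choose $\sigma\in W$ such that $(\sigma\mu,\sigma\lambda)$ is adapted, and put $\theta=\sigma^{-1}\theta^+$. By Lemma~\ref{exact}, $\Gamma$ is exact for $(\lambda,\theta)$.

If $A_\lambda$ has finite global dimension, then $R\Gamma$ is an equivalence. By exactness so is $\Gamma$, and hence $\lambda$ is regular.

Conversely, let $\lambda$ be regular. We check that $(\lambda,\theta)$ is admissible. Suppose that $\lambda+\bZ^I$ meets a hyperplane \eqref{real}. Then $\lambda\cdot\beta$ is real and $|\lambda\cdot\beta|>\frac12\mu\cdot\beta$. So $\lambda\cdot\beta$ has the sign of $\theta_0\cdot\beta\ne0$. This is also the sign of $\theta\cdot\beta$, because $\theta_0$ lies in the closure of the Weyl chamber of $\theta$. If $\lambda+\bZ^I$ meets a hyperplane \eqref{imag}, then $\lambda\cdot\delta$ and $\theta\cdot\delta$ are both positive.

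By Lemma~\ref{slices} and the induction hypothesis, the objects of $\ker\Gamma$ correspond to finite dimensional $A_{\lambda+N\theta}$-modules. Let us show that no simple object of this kind is killed by $\Gamma$. We apply $\sigma$, so that now $(\mu,\lambda)$ is adapted and $\theta=\theta^+$.

Consider the modules $K_{b\beta_\Lambda}$ for all pairs \eqref{pairs} and all $b\in B_u(\Lambda)$. By Proposition~\ref{canon} they are simple and pairwise non-isomorphic. By Proposition~\ref{sections} they have non-zero invariants. By Lemma~\ref{exact} they give distinct simple objects of $\Coh(\sA^\theta_\lambda)$, each with non-zero global sections.

The pair $(\mu,\lambda+N\theta)$ is adapted as well. So the corresponding simple $A_{\lambda+N\theta}$-modules are the invariants of the twists of $K_{b\beta_\Lambda}$ by the character $N\theta$. These are finite dimensional by Proposition~\ref{canon}. By Theorem~\ref{count} and \eqref{bound}, there are no other finite dimensional simple $A_{\lambda+N\theta}$-modules.

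Hence $\ker\Gamma=0$. The sheaf $\sA^\theta_\lambda$ is then a projective generator, so $\Gamma$ and $R\Gamma$ are equivalences. Therefore $A_\lambda$ has finite global dimension.
\end{proof}

The proof also identifies all the finite dimensional simple modules, and it shows exactly where the count of Theorem~\ref{count} applies.

\begin{cor}
For every regular $\lambda$, the algebra $A_\lambda$ has exactly $\dim L'_\mu$ finite dimensional simple modules. If $(\mu,\lambda)$ is adapted, they are the spaces $(K_{b\beta_\Lambda})^G$, and their dimensions are given by Propositions~\ref{residue} and~\ref{canon}.
\end{cor}

Section 2 holds for every quiver without loops. For a wild quiver, however, the weight $\xi$ may lie outside both the Tits cone and its negative. We do not know an analogue of Lemma~\ref{extremal} in that situation.

\end{document}
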